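# Nonuniqueness of bounded weak solutions of the unforced SQG equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the inviscid surface quasi-geostrophic (SQG) equation on $\mathbb R^2$, without external force, has infinitely many weak solutions in $L^\infty_t(L^1\cap L^\infty)$ with the same initial datum. The datum is radial and compactly supported. It lies in $C^\gamma$ for every $\gamma<1$ and in $H^s$ for every $s<2$. Thus uniqueness fails in Resnick's existence class. The result extends to the whole generalized SQG family. The proof is not computer assisted.

## 1. Introduction

Fix $0<\alpha<2$, let $\Lambda=(-\Delta)^{1/2}$, and consider
$$\partial_t\theta+v\cdot\nabla\theta=0,\qquad v=-\nabla^\perp\Lambda^{\alpha-2}\theta\qquad\text{on }\mathbb R^2.\tag{1}$$
The SQG equation is the case $\alpha=1$. The operator $\Lambda^{\alpha-2}$ is convolution with $c_\alpha|x|^{-\alpha}$, where $c_\alpha>0$, so $v=\mathcal K*\theta$ with $\mathcal K$ odd. We write (1) as $\partial_t\theta=B(\theta,\theta)$, where $B$ is the symmetric bilinear map given by
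$$\langle B(\theta,\theta),\varphi\rangle=\frac12\iint \mathcal K(x-x')\cdot\big(\nabla\varphi(x)-\nabla\varphi(x')\big)\,\theta(x)\theta(x')\,dx\,dx'.\tag{2}$$
For $\alpha\le1$ this equals $\int\theta\,v\cdot\nabla\varphi$. All pairings $\langle\cdot,\cdot\rangle$ are bilinear.

An **admissible solution** is a distributional solution of $\partial_t\theta=B(\theta,\theta)$ on $[0,\infty)$ that is weakly continuous in $L^2$ and satisfies
$$\|\theta(t)\|_{L^p}\le\|\theta(0)\|_{L^p}<\infty\qquad\text{for all }t\ge0,\ 1\le p\le\infty .$$

**Theorem 1.** *Let $0<\alpha<2$. There is a radial, compactly supported function $\theta_0$, smooth away from the origin, such that:*

1. *$\theta_0\in W^{s,p}(\mathbb R^2)$ for all $1\le p\le\infty$ and $0\le s<\alpha+2/p$.*
2. *Besides the stationary solution, (1) has an admissible solution with datum $\theta_0$ that is non-radial at a sequence of times tending to $0$.*

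*Consequently (1) has a continuum of admissible solutions with datum $\theta_0$.*

### Previous results

Resnick [Re] constructed global weak solutions of SQG for $L^2$ data in 1995. See [Ma] for $L^p$ data and [CCCGW] for the generalized equation. Uniqueness in Resnick's class has remained open.

* **Without force**, nonuniqueness was known through convex integration. Buckmaster, Shkoller and Vicol [BSV] obtained solutions of negative regularity. Dai, Giri and Radu [DGR] and Isett and Looi [IL] reached $\Lambda^{-1}\theta\in C^{1-}$. The best result in Lebesgue spaces that we know is that of Bruè, Jin and Nguyen [BJN]: nonuniqueness in $C_tL^p(\mathbb T^2)$ for $p=\frac43+10^{-5}$. These schemes violate conservation of the Hamiltonian, which cannot happen for $p\ge3$ [IV].
* **With a force**, Castro, Faraco, Mengual and Solera [CFMS] extended Vishik's method [Vi] to $0\le\alpha\le1$ and $s<\alpha+2/p$. Mengual and Solera [MS] treated the forced dissipative equations.
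* **For the unforced Euler equation** ($\alpha=0$), nonuniqueness with $L^p$ vorticity was recently proved by Coiculescu [Co], by Choi [Ch], and by Hou, Qin, Song and Zhang [HQSZ].

### What is new

Theorem 1 gives unforced nonuniqueness for SQG in every $L^p$, including $p=2$ and $p=\infty$. It also covers the more singular range $1<\alpha<2$.

For SQG the Hölder regularity of the datum is optimal. Suppose $\theta_0$ is radial, compactly supported and Lipschitz, and let $\theta$ be admissible with this datum. The quantity $Y^2=2\|\theta_0\|_{L^2}^2-2\langle\theta,\theta_0\rangle$ dominates $\|\theta-\theta_0\|_{L^2}^2$. As in (14) below, $(Y^2)'\le2\|\nabla\theta_0\|_{L^\infty}Y^2$, so $\theta\equiv\theta_0$.

We do not claim that the non-radial solutions keep the Sobolev or Hölder regularity of the datum at positive times.

### The idea

The mechanism of [MS] is that the instability of a radial vortex survives perturbation, and that rescaling packs infinite growth into finite time. A force sustains the rescaled vortex and, by Golovkin's trick, absorbs the quadratic term.

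We instead superpose discretely rescaled copies of one vortex. The sum is stationary without any force. The quadratic term of each copy then acts as the force on the next larger copy.

Such a relay between nested vortices, followed by a compactness argument, is also the architecture of [Co]. That proof uses global smooth Euler solutions and a computer-assisted spectral analysis. For $\alpha>0$ no global regularity theory is available, and for $\alpha\ge1$ a bounded scalar need not have bounded velocity. We therefore prove a relay estimate valid for *every* admissible solution with the relevant symmetry. It uses only an $L^2$ norm and negative Sobolev norms. (Two-norm proofs of nonlinear instability go back to [FSV].)

Consecutive copies are tuned to have unstable eigenvalues $\lambda$ and $(1-\delta)\lambda$. By resonance, the linear stage of the smaller copy sends a signal of size $1/\delta$. Its later nonlinear evolution contributes only $O(1)$ and cannot cancel this signal.

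## 2. Weak solutions and the nonlinearity

A function is *even* if $w(-x)=w(x)$. We write $\|w\|_{-s}$ for the $\dot H^{-s}(\mathbb R^2)$ norm, and $\mathcal H(w)=\|w\|_{\alpha/2-1}^2$.

**Lemma 2.** *Every even datum in $C_c^\infty$ has an even admissible solution. If admissible solutions have data converging in $L^1\cap L^\infty$, then a subsequence converges to an admissible solution, weakly in $L^2$ and locally uniformly in time.*

*Proof.* Fix $\varphi\in C_c^\infty$. The kernel in (2) is bounded by $C\min(|x-x'|^{-\alpha},|x-x'|^{-1-\alpha})$. It vanishes unless $x$ or $x'$ lies in $\operatorname{supp}\varphi$. So it is a limit in $(L^1+L^\infty)(\mathbb R^4)$ of continuous compactly supported functions. Hence (2) is bounded and sequentially weakly continuous on bounded subsets of $L^1\cap L^\infty$. The Arzelà–Ascoli theorem gives the second assertion.

For the first, mollify $\mathcal K$ with a radial mollifier. The resulting transport equation has a global smooth even solution that conserves all $L^p$ norms. The kernel bounds are uniform in the mollification, and we pass to the limit in the same way. ∎

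**Lemma 3.** *Let $\max(2,1+\alpha)<s<3$ and put*
$$b=\frac{2-\alpha}{s},\qquad \beta=\frac{s-1-\alpha}{s}.$$
*If $w\in L^1\cap L^\infty$, $\|w\|_{-s}\le X$ and $\|w\|_{L^2}\le Y$, then*
$$|\langle B(w,w),\varphi\rangle|\le C\,\||\xi|^2\hat\varphi\|_{L^1}\,\mathcal H(w),\tag{3}$$
$$\mathcal H(w)\le X^bY^{2-b},\qquad \|B(w,w)\|_{-s}\le C_sX^\beta Y^{2-\beta}.\tag{4}$$

*Proof.* Up to a constant factor, $\widehat{B(w,w)}(\xi)=\int m\,\hat w(\eta)\hat w(\zeta)\,d\eta$, where $\zeta=\xi-\eta$ and
$$m=(\eta^\perp\cdot\xi)\,(|\eta|^{\alpha-2}-|\zeta|^{\alpha-2}).$$
By symmetry assume $|\eta|\le|\zeta|$. Then $|m|\le2|\xi|^2|\eta|^{\alpha-1}|\zeta|^{-1}$ and $|\xi|\le2|\zeta|$. With $\bar\alpha=\max(\alpha,1)$, it follows that
$$|m|\le 2|\xi|^2|\eta|^{\alpha/2-1}|\zeta|^{\alpha/2-1},\qquad |m|\le C|\xi|^{\bar\alpha}|\eta|^{\alpha-\bar\alpha}.$$
By Cauchy–Schwarz,
$$|\widehat{B(w,w)}(\xi)|\le C\min\big(|\xi|^2\mathcal H(w),\ |\xi|^{\bar\alpha}\|w\|_{\alpha-\bar\alpha}\|w\|_{L^2}\big).\tag{5}$$
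This proves (3).

Let $N=(Y/X)^{1/s}$. Interpolation gives $\|w\|_{-r}\le N^{-r}Y$ for $0\le r\le s$, which bounds $\mathcal H(w)$. The right side of (5) is then at most $CY^2N^\alpha\min(|\xi/N|^2,|\xi/N|^{\bar\alpha})$. Since $1+\bar\alpha<s<3$, integration gives $\|B(w,w)\|_{-s}\le C_sY^2N^{1+\alpha-s}$. ∎

By (5), $B(\theta,\theta)$ is bounded in $\dot H^{-s}$ along any admissible solution. Even, mean-zero functions in $C_c^\infty$ belong to $\dot H^{-s}$ for $0\le s<3$. So admissible solutions with such data are Lipschitz in time with values in $\dot H^{-s}$, for $s$ as in Lemma 3.

## 3. The linearization in logarithmic coordinates

Use polar coordinates $(r,\phi)$ and put $y=\log r$ and $\mu=2+\alpha/2$. We represent a function in the angular mode $n\ge1$ as
$$w=r^{\alpha/2-2}f(y)e^{in\phi}.$$
Then $\Lambda^{\alpha-2}w=r^{-\alpha/2}(k_n*f)e^{in\phi}$, where
$$k_n(y)=c_\alpha\int_{-\pi}^{\pi}\frac{\cos n\phi\,d\phi}{(2\cosh y-2\cos\phi)^{\alpha/2}}=2\pi c_\alpha\sum_{j\ge0}\nu_j\nu_{j+n}e^{-(n+2j+\alpha/2)|y|}.\tag{6}$$
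Here $(1-z)^{-\alpha/2}=\sum\nu_jz^j$. Thus $1=\nu_0>\nu_1>\dots>0$ and $\nu_j\le C(1+j)^{\alpha/2-1}$.

The series shows that $0<k_{n+1}\le e^{-|y|}k_n$, that $e^{\mu|y|}k_2(y)$ has a positive limit as $|y|\to\infty$, and that $\hat k_n(\tau)=O(|\tau|^{\alpha-2})$. Termwise integration gives
$$\int e^{c|y|}|y|^ik_n(y)\,dy\le C_c\,n^{\alpha-2-i}\qquad(n\ge2,\ \ 0\le c<\mu,\ \ i=0,1).\tag{7}$$

A real *profile* $P\in C_c^\infty(\mathbb R)$ defines a vortex
$$\Theta(x)=\int_{\log|x|}^\infty e^{\alpha y}P(y)\,dy\ \in C_c^\infty(\mathbb R^2),\qquad \int\Theta=\pi\int e^{(2+\alpha)y}P\,dy.$$
Applying the formula for $\Lambda^{\alpha-2}$ to $\partial_1\Theta$ shows that its angular velocity is
$$\Omega=h*P,\qquad h(y)=e^{-(1+\alpha/2)y}k_1(y).$$
Put $h_0=2\pi c_\alpha\nu_1$. By (6), $\Omega(-\infty)=h_0\int P$ and $\Omega(+\infty)=0$. If $\int P=0$, then $\Omega$ and all its derivatives are $O(e^{-2|y|})$.

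The linearized operator $L_\Theta=2B(\Theta,\cdot)$ preserves angular modes and vanishes on radial functions. On mode $n$ it acts on $f$ as $-inA_n$, where
$$A_nf=A_n[P]f=\Omega f-P\,(k_n*f).$$
Negative modes are obtained by conjugation.

**Lemma 4.** *Let $2<s<3$ and $c=\mu-(3-s)$. On mode $n\ge2$, with constants independent of $n$,*
$$\|w\|_{-s}\simeq_s\|(n^2-\partial_y^2)^{-s/2}(e^{cy}f)\|_{L^2(\mathbb R)}.$$

*Proof.* On mode $n$ the Fourier transform is a Hankel transform. We use the classical formula
$$\int_0^\infty\rho^{z-1}J_n(\rho r)\,d\rho=2^{z-1}r^{-z}\,\frac{\Gamma((n+z)/2)}{\Gamma((n-z)/2+1)}\qquad(-n<\operatorname{Re}z<3/2)$$
at $z=1-s+i\tau$. By Plancherel's theorem for the Mellin transform, $\|w\|_{-s}$ is a constant times the $L^2(d\tau)$ norm of
$$\left|\frac{\Gamma((n+1-s+i\tau)/2)}{\Gamma((n+1+s+i\tau)/2)}\right|\ \widehat{e^{cy}f}(\tau).$$
Since $n+1-s\ge3-s>0$, Stirling's formula shows that the quotient is comparable to $(n^2+\tau^2)^{-s/2}$. ∎

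In the variable $F=e^{cy}f$, the kernel $k_n$ is replaced by $k_n^c=e^{cy}k_n$. Let $Q$ be the operator $F\mapsto P\,(k_n^c*F)$ on $L^2$. The kernel of $Q-Q^*$ is
$$k_n(y-y')\big[P(y)e^{c(y-y')}-P(y')e^{-c(y-y')}\big].$$
So (7) and Schur's test give
$$\|Q-Q^*\|_{L^2\to L^2}\le C_c\|P\|_{C^1}\,n^{\alpha-3}\qquad(n\ge 2,\ \ 0\le c<\mu).\tag{8}$$

We consider $A_n$ on $L^2(\mathbb R)$, on $L^2(S)$ for $S\supset\operatorname{supp}P$, and on $e^{-cy}H^{-s}(\mathbb R)$. On each space it is a real multiplication operator plus a compact operator. So its non-real spectrum consists of isolated eigenvalues of finite multiplicity.

Convolution with $k_n$ is smoothing, so the corresponding generalized eigenfunctions are smooth multiples of $P$. The non-real spectrum and its multiplicities are therefore the same on all these spaces. By (8), every eigenvalue $z$ satisfies
$$n|\operatorname{Im}z|\le C\|P\|_{C^1}\,n^{\alpha-2}.\tag{9}$$

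## 4. The vortex

Call $P$ **good with rate $\sigma>0$** if the following hold.

* **(a)** $A_2$ has an algebraically simple eigenvalue $z$ with $2\operatorname{Im}z=\sigma$. For some $\sigma_0\in[0,\sigma)$, every other eigenvalue $z'$ of $A_n$, $n=2,4,6,\dots$, satisfies $n\operatorname{Im}z'\le\sigma_0$.
* **(b)** The eigenfunction $f$ for $z$ satisfies $m_\pm:=\int e^{\pm\mu y}f\,dy\ne0$.

Condition (b) says that the unstable mode couples to both larger and smaller scales.

**Proposition 5.** *There is a good profile with rate $1$ such that $\int P=\int e^{(2+\alpha)y}P=0$.*

*Proof.* **Step 1: a neutral wave on one ring.** Let $I=[-\iota,\iota]$. Take a smooth $P_0$ that is positive in the interior of $I$ and zero elsewhere, with $h_0\int P_0=1$. Put $\Omega_0=h*P_0$. The operator
$$\mathsf Au=\Omega_0u-\sqrt{P_0}\,k_2*(\sqrt{P_0}\,u)$$
is self-adjoint on $L^2(I)$, with essential spectrum $\Omega_0(I)$. By (6), $h(y)\ge h_0e^{-(2+\alpha)|y|}$. Hence $\min_I\Omega_0\ge1-o(1)$ as $\iota\to0$.

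Again by (6),
$$e^{-|y|}k_1-k_2\le c_0h_0,\qquad c_0:=\nu_1^{-1}\sum_{j\ge0}\nu_j(\nu_{j+1}-\nu_{j+2})<1.$$
Also $h-e^{-|y|}k_1=O(|y|k_1(y))\to0$ as $y\to0$, because $k_1$ is integrable and decreasing in $|y|$. So the Rayleigh quotient of $\sqrt{P_0}$ is
$$\frac{\iint(h-k_2)(y-y')P_0(y)P_0(y')\,dy\,dy'}{\int P_0}\le c_0+o(1).$$
Fix $\iota$ small. Then $\omega=\min\operatorname{spec}\mathsf A$ is an isolated eigenvalue and $\omega<1$. Since $k_2>0$, the Perron–Frobenius theorem shows that it is simple, with a positive eigenfunction $u_0$.

The arithmetic–geometric mean inequality, with weights $e^{\pm(1+\alpha/2)(y-y')}$, gives
$$\langle k_1*(\sqrt{P_0}u_0),\sqrt{P_0}u_0\rangle\le\int\Omega_0u_0^2.$$
As $k_2<k_1$, we conclude that $0<\omega<1$.

**Step 2: two rings in resonance.** Let $P=P_0-\kappa P_0(\cdot+\ell)$, with $\kappa>0$ and $\ell$ large. Substitute $f=\sqrt{|P|}\,u$ and translate the second ring back to $I$. On $L^2(I)^2$, the operator $A_n$ becomes
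$$\begin{pmatrix}D_n^{1}&-E_n\\E_n^*&D_n^{2}\end{pmatrix},$$
with self-adjoint diagonal blocks. As $\ell\to\infty$, we have $D_2^1\to\mathsf A$ and $D_2^2\to1-\kappa\mathsf A$ in norm, locally uniformly in $\kappa$. By the intermediate value theorem, we can choose $\kappa=\kappa_\ell\to(1-\omega)/\omega$ so that
$$\min\operatorname{spec}D_2^1=\max\operatorname{spec}D_2^2=:\omega_\ell.$$
In each block this eigenvalue is simple and uniformly isolated. Its real unit eigenvectors $e_1,e_2$ tend to $u_0/\|u_0\|$. By (6) and the positivity of $u_0$,
$$\eta_\ell:=\langle E_2e_2,e_1\rangle\simeq\|E_2\|\simeq e^{-\mu\ell},\qquad\sup_{n\ge4}n\|E_n\|=o(e^{-\mu\ell}).$$
First-order perturbation theory splits the double eigenvalue $\omega_\ell$ into two simple eigenvalues $\omega_\ell\pm i\eta_\ell+O(\eta_\ell^2)$. Their eigenvectors are $(e_1,\mp ie_2)+o(1)$.

There are no other non-real eigenvalues for $n=2$. Indeed, the matrix is symmetric for the form $\|u_1\|^2-\|u_2\|^2$, so an eigenvector for a non-real eigenvalue has $\|u_1\|=\|u_2\|$. That eigenvalue then lies within $\|E_2\|$ of the spectra of both diagonal blocks, hence within $\|E_2\|$ of $\omega_\ell$.

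For $n\ge4$, all eigenvalues have imaginary part at most $\|E_n\|$. This proves (a). The first ring dominates $m_+$ and the second dominates $m_-$, so $u_0>0$ gives (b). Fix $\ell$ large.

**Step 3: adding a weak distant ring.** Let $P$ be good with rate $\sigma$, and let $\chi\in C_c^\infty(\mathbb R)$ be real. We claim that the following profiles are good for large $\ell$, with rates tending to $\sigma$:

* **(i)** $P+\kappa\chi(\cdot+\ell)$, if $|\kappa|\le c_\chi\sigma$, where $c_\chi>0$ depends only on $\chi$ and $\alpha$;
* **(ii)** $P+\kappa_\ell\chi(\cdot-\ell)$, if $\kappa_\ell\to0$.

In case (i), restrict to the two supports and translate the second one back. Then each $A_n$ converges in norm to
$$A_n[P]\oplus\big(\Omega(-\infty)+\kappa A_n[\chi]\big).$$
For small $c_\chi$, (8) shows that the skew-adjoint part of the second block has norm at most $\sigma/(2n)$. Norm perturbation for finitely many $n$, and (9) for the rest, give (a).

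Normalize the new eigenfunction $(f_1,f_2)$ so that $f_1\to f$. For $n=2$, the resolvent of the second limiting block at $z$ has norm at most $4/\sigma$. The second row of the eigenvalue equation and the asymptotics of $k_2$ therefore give
$$\|f_2\|_{L^2}\le C_\chi|\kappa|\sigma^{-1}e^{-\mu\ell}\,(|m_-|+o(1)).$$
For small $c_\chi$, the new ring thus changes $m_-$ by at most $|m_-|/2+o(1)$. It changes $m_+$ by $o(1)$. This gives (b).

In case (ii), the limit is $A_n[P]\oplus0$ and $\|f_2\|_{L^2}=o(e^{-\mu\ell})$. The same argument applies.

**Step 4: the two moments.** Use (ii), with $\chi\ge0$ and a suitable $\kappa_\ell=O(e^{-(2+\alpha)\ell})$, to make $\int e^{(2+\alpha)y}P=0$. Let $\sigma$ be the resulting rate.

Next choose $\chi$ with $\int\chi=1$ and $\int e^{(2+\alpha)y}\chi=0$. Choose an integer $N$ so that $\kappa=-N^{-1}\int P$ satisfies $|\kappa|\le c_\chi\sigma/2$. Apply (i) $N$ times with this $\kappa$, keeping the rate above $\sigma/2$. Now both moments vanish. Since $A_n[P]$ is linear in $P$, a positive multiple of $P$ has rate $1$. ∎

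Fix this $P$ and its vortex $\Theta$, which has mean zero. Put $L=L_\Theta$ and $\lambda=-2iz$, so that $\operatorname{Re}\lambda=1$.

The function $(k_2*f)/(\Omega-z)$ is an eigenfunction of the transpose of $A_2$. Since $z$ is simple, a multiple $g$ of it satisfies $\int fg=1$. The function $g$ and all its derivatives are $O(e^{-\mu|y|})$. Define
$$W=r^{\alpha/2-2}fe^{2i\phi},\qquad\Phi=\tfrac1{2\pi}r^{-\alpha/2}ge^{-2i\phi},\qquad\Pi w=\langle w,\Phi\rangle W+\langle w,\bar\Phi\rangle\bar W.$$
Then $W\in C_c^\infty$, $LW=\lambda W$ and $\langle Lw,\Phi\rangle=\lambda\langle w,\Phi\rangle$. The operator $\Pi$ is a projection commuting with $L$.

The function $\Phi$ is a multiple of $(\Omega-z)^{-1}\Lambda^{\alpha-2}(We^{-4i\phi})$. So it lies in $H^k(\mathbb R^2)$ for all $k$.

Finally, put $\Phi_R=R^2\Phi(\cdot/R)$. The norm $\||\xi|^2\hat\Phi_R\|_{L^1}$ is independent of $R$. As $R\to\infty$,
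$$\langle W,\Phi_R\rangle=\int f(y)\,R^\mu g(y-\log R)\,dy\longrightarrow c_*\ne0,\tag{10}$$
because the limit is a nonzero multiple of $m_+m_-$.

## 5. Towers of vortices

Let $\sigma_0<q<1$ and $R_*\ge3$. A **tower** is a finite sum
$$T(x)=\sum_{j=0}^Jq^jR_j^\alpha\,\Theta(x/R_j),\qquad R_0=1,\quad R_{j+1}\ge R_*R_j.$$
Its profile is $P_T=\sum q^jP(\cdot-\ell_j)$, where $\ell_j=\log R_j$. Its angular velocity is $\Omega_T=\sum q^j\Omega(\cdot-\ell_j)$. Since $\int P=0$, both are bounded in every $C^k(\mathbb R)$, uniformly in $q$ and in the tower.

Put $D=L_T-L$, so that $D=0$ if $J=0$. By Lemma 4, $L_T$ is bounded on each even angular mode of $\dot H^{-s}$, for $2<s<3$. Semigroups and Duhamel's formula are understood mode by mode.

**Lemma 6.** *Let $2<s<3$ and $\kappa>0$. There is a constant $C=C(s,\kappa)$, **independent of $q$**, with the following property. If $R_*$ is large enough in terms of $s,\kappa,q$, then for every tower and all $t\ge0$,*
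$$\|e^{tL_T}\|\le Ce^{(1+\kappa)t},\qquad\|e^{t(L_T-\Pi)}\|\le Ce^{(q+\kappa)t}\tag{11}$$
*on the even functions in $\dot H^{-s}$. Moreover,*
$$\|DW\|_{-s}\le CR_1^{s-3},\qquad|\langle Dw,\Phi\rangle|\le CR_1^{-2}\|w\|_{-s},\tag{12}$$
$$|\langle Lw,\Phi_R\rangle|\le C\|w\|_{-s}\qquad(R\ge1).\tag{13}$$

*Proof.* The angular modes are orthogonal and mode $0$ is trivial. On mode $n\ge2$ we use Lemma 4 and the variable $F=e^{cy}f$.

*High modes.* Let $\mathcal J=(N^2n^2-\partial_y^2)^{-s/2}$ with $N\ge1$. The norm $\|\mathcal JF\|_{L^2}$ is equivalent to that of Lemma 4, uniformly in $n$.

The standard commutator estimate bounds $[\langle\partial_y\rangle^{-s},\psi]\langle\partial_y\rangle^s$ on $L^2$ by $C\|\psi'\|_{C^k}$, for some $k=k(s)$. Rescaling $y$ by $Nn$ gives
$$\|\mathcal J\psi\mathcal J^{-1}-\psi\|_{L^2\to L^2}\le C/(Nn)\qquad\text{for }\psi=\Omega_T,\ P_T.$$
Combine this with (7), (8) and the skew-adjointness of $in\Omega_T$. For $n\ge4$, solutions of either linear equation satisfy
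$$\tfrac d{dt}\|\mathcal JF\|_{L^2}\le C\,(N^{-1}+n^{\alpha-2})\,\|\mathcal JF\|_{L^2}.$$
Choosing $N$ large proves (11) for $n\ge n_0(s,\kappa)$.

*Low modes.* Fix an even $n$ with $2\le n<n_0$, and work on $H^{-s}(\mathbb R)$. The generator is $M=\sum M_j$, where $M_j$ is $q^j$ times a translate of the generator for $\Theta$. For the second bound in (11), $\Pi$ is subtracted from $M_0$.

Let $\varrho=1$ for the first bound and $\varrho=q$ for the second. The growth bound of a bounded operator equals its spectral bound. So (a) gives
$$\|e^{tM_j}\|\le Ce^{(\varrho+\kappa/2)t},$$
with $C$ independent of $j$ and $q$.

Fix $t_*>0$. Below, $o(1)$ refers to $R_*\to\infty$ with $q,t_*$ fixed, uniformly in the tower and in $t\in[0,t_*]$. Take $\chi\in C_c^\infty(-\frac13,\frac13)$ equal to $1$ near $0$, and put $\chi_j=\chi((y-\ell_j)/\log R_*)$. These cutoffs have disjoint supports. Since $\Omega$ decays and the remaining parts of the generator are compact,
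$$\|(1-\chi_j)M_j\|+\|M_j(1-\chi_j)\|\le q^jo(1).$$
Hence $\|M_iM_j\|\le q^{i+j}o(1)$ for $i\ne j$. Likewise, $N_j:=e^{tM_j}-1=M_j\int_0^te^{t'M_j}dt'$ satisfies $\|N_j-\chi_jN_j\chi_j\|\le q^jo(1)$.

Put $U=1+\sum N_j$. Then $U(0)=1$ and
$$U'-MU=-\sum_{i\ne j}M_iN_j=o(1).$$
Therefore $e^{tM}=1+\sum\chi_jN_j\chi_j+o(1)$.

The maps $F\mapsto(\chi_jF)_j$ and $(F_j)\mapsto\sum\chi_jF_j$ are uniformly bounded between $H^{-s}$ and $\ell^2(H^{-s})$. This is clear for $L^2$ and $H^3$, and follows for $H^{-s}$ by interpolation and duality. Thus, for large $R_*$,
$$\|e^{tM}\|\le C_1e^{(\varrho+\kappa/2)t}\qquad(0\le t\le t_*),$$
with $C_1$ independent of $q$ and $t_*$. Choose $t_*$ with $C_1\le e^{\kappa t_*/2}$ and iterate. This proves (11).

*The remaining bounds.* These concern only mode $2$. First,
$$\big\|e^{cy}\big(\Omega(\cdot-\ell_j)f-P(\cdot-\ell_j)\,k_2*f\big)\big\|_{L^2}\le C\big(e^{-2\ell_j}+e^{(c-\mu)\ell_j}\big)\le CR_j^{s-3}.$$
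Next, $\Omega(\cdot-\ell_j)$, $P(\cdot-\ell_j)$ and their derivatives are $O(e^{2(y-\ell_j)})$. Hence
$$\big\|e^{-cy}\big(\Omega(\cdot-\ell_j)g-k_2*(P(\cdot-\ell_j)g)\big)\big\|_{H^3}\le CR_j^{-2}.$$
Summing over $j\ge1$ gives (12).

Finally, $g_R=R^\mu g(\cdot-\log R)$ and its derivatives are $O(e^{\mu y})$, uniformly in $R$. Since $0<\mu-c<1$, the function $e^{-cy}(\Omega g_R-k_2*(Pg_R))$ is bounded in $H^3$. This gives (13). ∎

## 6. Passing the instability to the next vortex

Fix $s_0$ with $\max(14/5,1+\alpha)<s_0<3$. For $0<\delta<\min(1/100,1-\sigma_0)$, put
$$q=1-\delta,\qquad\gamma=\min\Big(\frac\delta{10},\frac{3-s_0}2\Big),\qquad s_1=3-\gamma.$$
For $s\in\{s_0,s_1\}$, the exponents of Lemma 3 satisfy $0<b<5/7$ and $0<\beta<2/3$.

We choose $\delta$ first and $R_*$ afterwards. In this section **$C$ is independent of $\delta$**, while $C_\delta$ may depend on it. We write $C_s$ for $C$ if $s=s_0$ and for $C_\delta$ if $s=s_1$. No constant depends on the tower or on the solution.

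Let $\theta$ be an even admissible solution with mean-zero datum in $C_c^\infty$. Let $\mathcal E$ be the squared $L^2$ norm of that datum. For radial $T\in C_c^\infty$, define
$$Y[T]^2=\|\theta-T\|_{L^2}^2+\big(\mathcal E-\|\theta\|_{L^2}^2\big)=\mathcal E-2\langle\theta,T\rangle+\|T\|_{L^2}^2.$$
This includes any loss of $L^2$ norm, so we can restart estimates at any time. Clearly $Y[T]\ge\|\theta-T\|_{L^2}$ and $|Y[T]-Y[\tilde T]|\le\|T-\tilde T\|_{L^2}$.

Put $w=\theta-T$. Since $B(T,T)=0$ and $L_Tw$ has no radial part,
$$\partial_tw=L_Tw+B(w,w),\qquad\tfrac d{dt}Y[T]^2=-2\langle B(w,w),T\rangle.\tag{14}$$
For a tower, $\||\xi|^2\hat T\|_{L^1}\le C\sum R_j^{\alpha-2}\le C$. So (3) and (4) give, for $s\in\{s_0,s_1\}$ and $t\ge t'$,
$$Y[T](t)^b\le Y[T](t')^b+C\int_{t'}^t\|w\|_{-s}^b.\tag{15}$$

Say that $\theta$ is **$R$-primed for $T$** at a given time if, with $d=R^{-10\gamma}$ and $w=\theta-T$,
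$$\tfrac d2\le|\langle w,\Phi\rangle|\le2d,\qquad\|w-\Pi w\|_{-s_1}\le d^{1.1-\delta/2},\qquad Y[T]\le d^{0.8}.\tag{16}$$

**Proposition 7.** *There are $\delta$ and $R_*$ with the following property. Let $T$ be a tower with $J\ge1$, and put $R=R_1$. If $J\ge2$, assume $R_2/R_1\ge R/2$. Define*
$$\theta^+(\tau,x)=q^{-1}R^{-\alpha}\theta(\tau/q,Rx),\qquad T^+(x)=q^{-1}R^{-\alpha}(T-\Theta)(Rx).$$
*If $\theta$ is $R$-primed for $T$ at time $t_0$, then $\theta^+$ is $(R/2)$-primed for $T^+$ at some time in $[qt_0,\ qt_0+7\log R]$.*

Here $\theta^+$ is again an admissible solution, and $T^+$ is again a tower.

*Proof.* We write $o(1)$ for quantities that tend to zero as $R_*\to\infty$ with $\delta$ fixed.

Shift the time variable so that $e^{t_0}=|\langle w(t_0),\Phi\rangle|\in[d/2,2d]$. Then $\Pi w(t_0)=w_{\rm lin}(t_0)$, where
$$w_{\rm lin}(t)=2\operatorname{Re}(a_*e^{\lambda t}W),\qquad|a_*|=1.$$
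Put
$$\tilde w=w-w_{\rm lin},\qquad u=\Theta+w,\qquad Y=Y[T],\qquad Z=Y[T-\Theta],\qquad t_1=(2-\alpha)\log R.$$

**Step 1: the smaller vortex.** We claim that
$$\|\tilde w\|_{-s_0}\le Ce^{1.07t},\qquad\mathcal H(w)\le Ce^{1.6t},\qquad\|u\|_{-s_1}\le C_\delta\qquad(t_0\le t\le0),\tag{17}$$
$$\mathcal H(u)\le Ce^{0.8t},\qquad Z\le C\qquad(0\le t\le t_1).\tag{18}$$

By (16), $\|\tilde w(t_0)\|_{L^2}\le2d^{0.8}$ and $\|\tilde w(t_0)\|_{-s_1}\le d^{1.095}$. We have $s_0/s_1>14/15$ and $(14\cdot1.095+0.8)/15>1.07$. Interpolation therefore gives $\|\tilde w(t_0)\|_{-s}\le e^{1.07t_0}$ for both values of $s$.

The equation for $\tilde w$ is $\partial_t\tilde w=L_T\tilde w+Dw_{\rm lin}+B(w,w)$. By (12), for $t\ge t_0$,
$$\|Dw_{\rm lin}\|_{-s}\le C_sd^{0.1}e^t\le C_se^{1.1t}.$$
Using (11) with $\kappa=0.05$, and (4), we obtain
$$\|\tilde w(t)\|_{-s}\le C_s\big(e^{1.07t}+e^{1.1t}\big)+C_s\int_{t_0}^te^{1.05(t-t')}\|w\|_{-s}^\beta Y^{2-\beta}\,dt'.\tag{19}$$

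Take $s=s_0$. As long as $t\le0$ and $\|\tilde w\|_{-s_0}\le e^t$, (15) gives $Y\le Ce^{0.8t}$. Then (19) gives $\|\tilde w\|_{-s_0}\le Ce^{1.07t}$. By continuity these bounds hold on $[t_0,-t_*]$, for some $t_*>0$ independent of $\delta$ and $R$. In particular $Z(-t_*)\le C$.

Now continue for as long as $t\le t_1$ and $Z(t)\le Z(-t_*)+1$. On the whole interval from $t_0$ we then have $Y\le C\min(e^{0.8t},1)$. Let $K_s$ be the supremum of
$$\|w(t)\|_{-s}\big/\max(e^{0.8t},e^{1.1t})$$
on this interval. Since $1.1\beta<0.8$, (19) gives $K_s\le C_s(1+K_s^\beta)$. As $\beta<1$, it follows that $K_s\le C_s$ for both values of $s$.

Since $1.1b<0.8$, (4) now gives $\mathcal H(u)\le C\max(1,e^{0.8t})$. Apply (14) and (3) with background $T-\Theta$. This yields $|(Z^2)'|\le CR^{\alpha-2}\mathcal H(u)$. So after time $-t_*$, the quantity $Z^2$ changes by at most
$$CR^{\alpha-2}e^{0.8t_1}=CR^{-0.2(2-\alpha)}=o(1).$$
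The interval therefore reaches $t_1$, and (17) and (18) follow.

**Step 2: resonance.** Define
$$I(t)=\langle B(u,u),\Phi_R\rangle,\qquad S=\int_{t_0}^{t_1}e^{-q\lambda t}I(t)\,dt.$$
We have $B(u,u)=Lw_{\rm lin}+L\tilde w+B(w,w)$. By (3), (13) and (17),
$$I(t)=\lambda a_*e^{\lambda t}\langle W,\Phi_R\rangle+O(e^{1.07t})\qquad(t_0\le t\le0).$$
By (3) and (18), $I(t)=O(e^{0.8t})$ on $[0,t_1]$. Both implied constants are independent of $\delta$. Since $0.99<q<1$,
$$\Big|S-a_*\langle W,\Phi_R\rangle\,\frac{1-e^{\delta\lambda t_0}}{\delta}\Big|\le C_0,$$
with $C_0$ independent of $\delta$.

**Fix $\delta$ so that $|c_*|/\delta\ge C_0+2$.** By (10), and since $e^{\delta t_0}=o(1)$, for large $R_*$ we get
$$1\le|S|\le\int_{t_0}^{t_1}e^{-qt}|I(t)|\,dt\le C_\delta.\tag{20}$$

**Step 3: upper bounds at the larger vortex.** Put $\varepsilon=R^{-4-\alpha}$, $\tau_0=qt_0$, and
$$w^+=\theta^+-T^+=q^{-1}R^{-\alpha}u(\tau/q,R\,\cdot).$$
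Let $X^+=\|w^+\|_{-s_1}$, and let $Y^+$ be the quantity $Y[T^+]$ for $\theta^+$. From now on $b$ and $\beta$ refer to $s_1$. By scaling, (17) and (18),
$$X^+\le C_\delta\,\varepsilon R^\gamma\ \text{ on }[\tau_0,0],\qquad Y^+(0)\le CR^{-1-\alpha}.\tag{21}$$

Let $d_+=(R/2)^{-10\gamma}\in[d,2d]$. Define $\tau_2$ by
$$q^{-1}\varepsilon|S|e^{\tau_2}=d_+.$$
By (20), $\varepsilon e^{\tau_2}\simeq_\delta d$ and $3\log R\le\tau_2\le6\log R$. In particular $\tau_2>qt_1$ and $\tau_2-\tau_0\le7\log R$.

Set $\kappa=\gamma/60$ and $G(\tau)=\varepsilon R^\gamma e^{(1+\kappa)\tau}$. On $[0,\tau_2]$,
$$G(\tau)\le d^{-0.11}\varepsilon e^\tau\le C_\delta d^{0.89}.$$
Suppose $X^+\le KG$ on an initial subinterval of $[0,\tau_2]$. Then (15) gives $Y^+\le C_\delta(R^{-1-\alpha}+KG)$ there. The definitions of $b$ and $\beta$ give the identities
$$(\varepsilon R^\gamma)^\beta R^{-(1+\alpha)(2-\beta)}=\varepsilon R^\gamma,\qquad(\varepsilon R^\gamma)^bR^{-(1+\alpha)(2-b)}=\varepsilon.$$
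So (4) yields
$$\|B(w^+,w^+)\|_{-s_1}\le C_\delta\big(K^\beta\varepsilon R^\gamma e^{0.8\tau}+K^2G^2\big).$$
Duhamel's formula and (11) then give $X^+\le C_\delta(1+K^\beta+K^2d^{0.89})G$. Choose $K$ large depending on $\delta$, and then $R_*$ large. The last bound becomes $X^+\le KG/2$. By continuity, on all of $[0,\tau_2]$,
$$X^+\le C_\delta G,\qquad Y^+\le C_\delta d^{0.89},\tag{22}$$
$$\|B(w^+,w^+)\|_{-s_1}\le C_\delta\big(\varepsilon R^\gamma e^{0.8\tau}+G^2\big),\qquad\mathcal H(w^+)\le C_\delta\big(\varepsilon e^{0.8\tau}+G^2\big).\tag{23}$$
In particular $Y^+(\tau_2)\le d_+^{0.8}$. This is the third condition in (16).

**Step 4: the amplitude.** Let $a=\langle w^+,\Phi\rangle$ and $D^+=L_{T^+}-L$. By (14),
$$e^{-\lambda\tau}a(\tau)=e^{-\lambda\tau_0}a(\tau_0)+\int_{\tau_0}^\tau e^{-\lambda\tau'}\big\langle B(w^+,w^+)+D^+w^+,\Phi\big\rangle\,d\tau'.\tag{24}$$
By scaling, $\langle B(w^+,w^+),\Phi\rangle=q^{-2}\varepsilon I(\tau/q)$. So the quadratic term on $[\tau_0,qt_1]$ contributes exactly $q^{-1}\varepsilon S$. We show that the other three contributions are $o(\varepsilon)$.

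*The initial term.* We have $a(\tau_0)=q^{-1}\varepsilon\langle w(t_0),\Phi_R\rangle$ and $\|\Phi_R\|_{\dot H^{s_1}}\le C_\delta R^\gamma$. By (10) and (16),
$$|a(\tau_0)|\le C_\delta\varepsilon\big(d+R^\gamma d^{1.1-\delta/2}\big)\le C_\delta\varepsilon d^{1-\delta/2}.$$
Since $e^{-\tau_0}\le2d^{-1+\delta}$, this term contributes at most $C_\delta\varepsilon d^{\delta/2}$.

*The outer vortices.* By (21) and (22), $e^{-\tau}X^+\le C_\delta\varepsilon d^{-1.1}$ on $[\tau_0,\tau_2]$. By (12), the term with $D^+$ contributes at most $C_\delta\varepsilon R^{-2}d^{-1.1}\log R=o(\varepsilon)$.

*Late times.* By (3) and (23), the quadratic term on $[qt_1,\tau_2]$ contributes at most
$$C_\delta\big(\varepsilon e^{-0.2qt_1}+e^{-\tau_2}G(\tau_2)^2\big)\le C_\delta\varepsilon\big(e^{-0.2qt_1}+d^{0.78}\big)=o(\varepsilon).$$

Since $|S|\ge1$, we conclude that $|a(\tau_2)|=(1+o(1))d_+$. This is the first condition in (16). These estimates bound the integrals of absolute values, so (20) and (24) also give
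$$|a(\tau)|\le C_\delta\varepsilon e^\tau\qquad(0\le\tau\le\tau_2).\tag{25}$$

**Step 5: the remainder.** The function $w^\perp=(1-\Pi)w^+$ satisfies $\Pi w^\perp=0$. Hence
$$\partial_\tau w^\perp=(L_{T^+}-\Pi)w^\perp+D^+\Pi w^+-\Pi D^+w^++(1-\Pi)B(w^+,w^+).$$
By (12), (22) and (25), the two terms containing $D^+$ have $\dot H^{-s_1}$ norm at most $C_\delta d^{0.1}\varepsilon e^\tau$. Use the second bound in (11) with $\kappa=\delta/2$, together with (21) and (23):
$$\|w^\perp(\tau_2)\|_{-s_1}\le C_\delta\big(\varepsilon R^\gamma e^{(1-\delta/2)\tau_2}+d^{1.1}+d^{1.78}\big).$$
Since $\tau_2\ge3\log R$ and $\gamma\le\delta/10$, the first term is at most $C_\delta dR^{\gamma-3\delta/2}\le C_\delta d^{1.1}$. Thus, for large $R_*$,
$$\|w^\perp(\tau_2)\|_{-s_1}\le C_\delta d^{1.1}\le d_+^{1.1-\delta/2}.$$
This is the second condition in (16). ∎

## 7. Proof of Theorem 1

Take $\delta$ and $R_*$ from Proposition 7, enlarging $R_*$ if necessary. Put $\rho_k=2^kR_*$, $r_0=1$ and $r_k=r_{k-1}/\rho_k$. Define
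$$\Theta_k(x)=q^{-k}r_k^\alpha\,\Theta(x/r_k),\qquad\theta_0=\sum_{k\ge0}\Theta_k.$$
We have $\|\Theta_k\|_{W^{s,p}}\le C_{s,p}\,q^{-k}r_k^{\alpha+2/p-s}$ and $r_k\le2^{-k(k+1)/2}$. So the series converges in all the spaces in assertion 1. It is locally finite away from the origin. Its partial sums are smooth and radial, hence stationary. By Lemma 2, $\theta_0$ is a stationary admissible solution.

Let $d_k=\rho_k^{-10\gamma}$. Let $\theta^N$ be any even admissible solution with datum
$$\sum_{k=0}^N\Theta_k+2d_Nq^{-N}r_N^\alpha\operatorname{Re}W(\cdot/r_N).$$
These data are smooth, compactly supported and of mean zero. They converge to $\theta_0$ in $L^1\cap L^\infty$. For $k\le N$, define
$$\theta^{N,k}(t,x)=q^kr_k^{-\alpha}\,\theta^N(q^kt,r_kx),\qquad T_k(x)=q^kr_k^{-\alpha}\sum_{i\le k}\Theta_i(r_kx).$$
Then $T_k$ is a tower with successive ratios $\rho_k,\rho_{k-1},\dots,\rho_1$. In the notation of Proposition 7,
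$$(\theta^{N,k})^+=\theta^{N,k-1},\qquad T_k^+=T_{k-1},\qquad\rho_k/2=\rho_{k-1}.$$

At time $0$ we have $\theta^{N,N}-T_N=2d_N\operatorname{Re}W$. So $\theta^{N,N}$ is $\rho_N$-primed for $T_N$. Apply Proposition 7 repeatedly. For each $k\le N$, we obtain a time $t_k^N$, in the original variables, such that
$$0\le t_k^N\le\bar t_k:=7\sum_{j>k}q^{j-1}\log\rho_j$$
and
$$\big|\langle\theta^N(t_k^N),\Phi(\cdot/r_k)\rangle\big|\ge\tfrac12d_k\,q^{-k}r_k^{2+\alpha}.\tag{26}$$
Here we used that radial functions pair to zero with $\Phi$. Both bounds are independent of $N$, and $\bar t_k\to0$ as $k\to\infty$.

By Lemma 2 and a diagonal argument, there is a subsequence along which $\theta^N$ converges to an admissible solution $\theta$ with datum $\theta_0$, and $t_k^N\to t_k\in[0,\bar t_k]$ for every $k$. The weak convergence is locally uniform in time, so (26) passes to the limit. Therefore $\theta(t_k)$ is not radial. In particular $t_k>0$, and $t_k\to0$. This proves assertion 2.

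Finally, for $t'\ge0$ let $\theta_{t'}(t)=\theta(\max(t-t',0))$. Since $\theta_0$ is stationary, each $\theta_{t'}$ is an admissible solution with datum $\theta_0$. The infimum of the times at which $\theta_{t'}$ is non-radial equals $t'$. So these solutions are pairwise distinct. ∎
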